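\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumerate}
\usepackage[colorlinks]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
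\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title{Locally soluble curves of odd index\\ in quadratic twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Period and index}

Let $C$ be a genus one curve over $\Q$ with Jacobian $E$. Its \emph{period} is the order of its class in $H^1(\Q,E)$, and its \emph{index} is the least positive degree of a rational divisor on $C$. Sharif showed that for fixed $E$ every pair permitted by Lichtenbaum's divisibility conditions occurs~\cite{sha12}, and he used this to prescribe the two invariants in higher genus~\cite{sha15}. The question is much harder if $C$ is required to have points everywhere locally. Period and index then agree~\cite{cas62}, and their possible values are the orders of the elements of the Shafarevich--Tate group $\Sha(E)$.

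We study these groups for the quadratic twists $E_d$ of a fixed curve, with $d$ squarefree and ordered by $|d|$. The heuristics of~\cite{del01,bklpr} predict that, in rank zero, each finite group occurs as $\Sha$ with probability zero. Radziwi\l\l{} and Soundararajan conjecture more precisely that $\#\Sha(E_d)$ is usually $|d|^{1/2+o(1)}$ in rank zero. They prove the upper bound for the analytic order~\cite{rs15}, but their lower bound requires the generalized Riemann hypothesis and covers only a positive proportion of twists~\cite{rs24}.

The $2$-primary part is understood through the following theorems.

\begin{theorem}[Smith, \cite{smi22}]\label{smith}
Suppose $E(\Q)[2]=0$. The group $\Sel_{2^\infty}(E_d)$ has corank $0$ and corank $1$, each with density $1/2$. For each $v$, the set of $d$ for which it has order $2^v$ has a density, and these densities sum to $1/2$.
\end{theorem}

\begin{theorem}[OpenAI, \cite{oa1,oa2}]\label{bsd}
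If the $2^\infty$-Selmer group of an elliptic curve over $\Q$ has corank $0$ or $1$, then its rank and analytic rank equal that corank, $\Sha$ is finite, and the full Birch--Swinnerton-Dyer formula holds.
\end{theorem}

Thus the twists of rank zero have density $1/2$, and almost all of them have finite $\Sha$. In Smith's distribution about $42\%$ of these have $\Sha[2]=0$, so the $2$-part does not even show that $\Sha$ is usually nonzero. The growth has to come from the odd part. Elements of order $3$ have been found in a positive proportion of twists of certain curves with a $3$-isogeny~\cite{bkls}, but a general curve has no isogeny to exploit. Our main result is this.

\begin{theorem}\label{main}
Let $E/\Q$ be an elliptic curve whose $2$-adic Galois representation is surjective. Then for every $k\geq3$, as $E_d$ runs over the twists of rank zero, the odd part of $\#\Sha(E_d)$ is equidistributed among the odd squares modulo $2^k$. Its distribution is independent of the $2$-part of $\#\Sha(E_d)$.
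\end{theorem}

Letting $k$ grow, we obtain the predicted behavior.

\begin{corollary}
For such $E$ and any $B$, the twists of rank zero for which the odd part of $\#\Sha(E_d)$ is at most $B$ have density zero. In particular, almost every twist of rank zero is the Jacobian of an everywhere locally soluble curve whose period and index are odd and greater than $1$.
\end{corollary}

The hypothesis can be checked modulo $8$~\cite{dd12}, so by Hilbert irreducibility it holds for $100\%$ of elliptic curves. The theorem does not say which primes divide $\#\Sha(E_d)$. Whether infinitely many primes occur over $\Q$ remains open; see~\cite{bc26}.

Besides Theorem~\ref{bsd}, we rely on one other recent preprint: Chi, Liu and Nie prove that the Manin constant of every optimal elliptic curve over $\Q$ is $1$~\cite{cln26}. The odd part of Theorem~\ref{bsd} is used only to translate a statement about $L$-values into one about $\Sha$.

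\section{Outline of proof}

Write $T=T_2E$ and $V=E[2]$. Let $\Omega$ be the total real period and $\Tam$ the product of the finite Tamagawa numbers, and put
\[
h(d)=\frac{L(E_d,1)}{\Omega(E_d)\Tam(E_d)}.
\]
Let $S$ be a finite set of places containing $2$, $\infty$ and the bad primes of $E$. Let $\sD=\sD(S)$ be the set of positive squarefree integers which are squares at all places of $S$. The root number of $E_d$ is constant on $\sD$, and $\Omega(E_d)=\Omega(E)/\sqrt d$ there. We will prove the following estimate.

\begin{proposition}\label{sum}
Let $E$ be as in Theorem~\ref{main}, and suppose $\Sel_2(E)=0$. Let $\psi$ be a character of $\Z_2^\times$ of conductor $2^{k+1}\geq16$, and let $v\geq0$. Put $\phi(d)=\psi(h(d)/2^v)$ if $v_2(h(d))=v$, and $\phi(d)=0$ otherwise. Then the sum of $\phi(d)$ over the $d\leq X$ in $\sD$ which lie in any fixed residue class is $o(X)$.
\end{proposition}

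There are three steps. First we show that the twisted central values of $E$ generate the determinant of a Selmer complex over an integral $2$-adic group ring. Next we reduce this identity modulo $2$. Together with duality, it expresses certain alternating products of the $h(d)$, to high $2$-adic precision, through a matrix of Frobenius symbols. Finally we show that these symbols oscillate, and apply the Cauchy--Schwarz inequality.

Several ideas come from earlier work. Comparing twists on grids of primes by means of bilinear symbols is Smith's method~\cite{smi22}. Group ring congruences between twisted $L$-values go back to Mazur and Tate~\cite{mt87}, and are applied to nonvanishing in~\cite{kn23,oa1,bt26}. The use of a limit of tame cyclic extensions to control integrality at $2$ follows~\cite{oa1}. These applications concern the valuation of $h(d)$, whereas we need its unit part.

For a prime $q\notin S$, fix a place of $\overline\Q$ above $q$ and a Frobenius element $\varphi_q$. Call $q$ \emph{silent} if $\varphi_q$ has order $3$ on $V$, and \emph{active} otherwise. At a silent prime the local cohomology of $V$ vanishes, and it still vanishes over any Galois $2$-extension. We will choose primes with the following standard lemma.

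\begin{lemma}\label{cheb}
Let $K\supset\Q(V)$ be Galois over $\Q$, and let $\sS\subset H^1(\Q,V)$ be a finite subspace which injects into $H^1(K,V)$. Then $G_K\to\Hom(\sS,V)$ is surjective. The injectivity is automatic if $K$ is the compositum of $\Q(V)$ with an abelian field.
\end{lemma}

\begin{proof}
The image is a $G_\Q$-submodule on which no nonzero element of $\sS$ vanishes. It is everything because $V$ is absolutely irreducible. In the last case, $\Gal(K/\Q)$ has a normal subgroup of order $3$ without invariants on $V$, so $H^1(K/\Q,V)=0$.
\end{proof}

\begin{lemma}\label{reduce}
Proposition~\ref{sum} implies Theorem~\ref{main}.
\end{lemma}

\begin{proof}
When $h(d)\neq0$ it equals the square $\#\Sha(E_d)$, apart from the finitely many twists with rational torsion. By Theorems~\ref{smith} and~\ref{bsd}, it suffices to show that $\phi$ has mean zero on all squarefree integers. Surjectivity is preserved by twisting, since $-1$ is a square in $\GL_2(\Z_2)$.

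Call $d_0\sD(S')$ a \emph{family} if $S'\supset S$ contains the primes dividing $d_0$. A family is cut out by a sign and congruence conditions. Given a set of primes with divergent sum of reciprocals, almost every squarefree $e$ has a prime factor $q$ in that set for which $e/q$ is a square modulo $q$. Indeed, these events are independent, with probabilities $1/(2q+2)$. Apply this with $e$ the positive prime-to-$S$ part of $d$, and with the primes $q$ in the same square classes as $e$ at $S$. We find that finitely many families cover the squarefree integers up to arbitrarily small density.

Suppose $\dim\Sel_2(E_{d_0})\geq2$. By Lemma~\ref{cheb}, a positive density of primes $q\in\sD(S')$ split in $\Q(V)$ and make $\Sel_2(E_{d_0})\to H^1_{\rm ur}(\Q_q,V)$ surjective. By global duality $\Sel_2(E_{d_0q})$ is then the kernel of this map, as in~\cite{mr10}. Finitely many of the families $d_0q\sD(S'\cup\{q\})$ cover $d_0\sD(S')$ up to small density. By induction we may assume $\dim\Sel_2(E_{d_0})\leq1$.

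If the dimension is $1$, the root number is $-1$ and $\phi$ vanishes on the family. If it is $0$, we apply Proposition~\ref{sum} to $E_{d_0}$. The residue class in that proposition lets us remove the overlaps between families.
\end{proof}

\emph{From now on we assume $\Sel_2(E)=0$.} By Theorem~\ref{bsd}, $h(1)$ is a $2$-adic unit.

We will also need some notation for determinants~\cite{km76}. Call a perfect complex over a local ring \emph{square} if it is represented by a square matrix in degrees $1$ and $2$. A basis of its determinant line fixes the determinant $\delta$ of this matrix. Without a basis, $\delta$ is defined up to a unit. It commutes with base change, and it is multiplicative on mapping fibre sequences of square complexes, because the matrix of the middle term can be taken block triangular.

\section{Central values}

Let $m$ be squarefree and prime to $S$, and let $\Sigma=S\cup\{q\mid m\}$. Let $F\subset\Q(\mu_m)$ be a real field whose Galois group $H$ is a $2$-group, and put $R=\Z_2[H]$. Define $\theta_m\in\Q[H]$ by its values at the characters $\chi$ of $H$:
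\begin{equation}\label{theta}
\chi(\theta_m)=\frac{m\,L^{(m)}(E,\bar\chi,1)}{\Omega(E)\,\tau_m(\bar\chi)}
=\frac{\tau(\chi)L(E,\bar\chi,1)}{\Omega(E)}\prod_{q\mid m,\ q\nmid f_\chi}\bigl(a_q-\bar\chi(q)-q\chi(q)\bigr).
\end{equation}
Here $L^{(m)}$ omits the Euler factors at $m$, $f_\chi$ is the conductor, and $\tau_m$ and $\tau$ are the Gauss sums modulo $m$ and $f_\chi$.

\begin{lemma}
We have $\theta_m\in R$.
\end{lemma}

\begin{proof}
We may assume $m>1$. Let $[x]$ be the modular symbol $\sum_n a_ne^{2\pi inx}/n$. Every cusp $t/m$ is equivalent to $0$, whose image on the optimal curve is a rational torsion point, and so has odd order. The isogeny to $E$ has odd degree and the Manin constant is $1$. Hence $[t/m]+[-t/m]\in\Omega(E)\Z_{(2)}$. Now
\[
mL^{(m)}(E,\bar\chi,1)=\sum_{b\in(\Z/m)^\times/\pm1}\bar\chi(b)\sum_{t\bmod m}\zeta_m^{-tb}\bigl([t/m]+[-t/m]\bigr),
\]
and the $\tau_m(\bar\chi)$ are the values of a unit of $\Z_{(2)}[\zeta_m][H]$.
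\end{proof}

Let $\sE$ be the $2$-adic completion of $\bigoplus_{w\mid2}E_0(F_w)$, where $E_0$ denotes the points with nonsingular reduction. Since $2$ is unramified in $F$, this $R$-module is cohomologically trivial. Define
\begin{align*}
D&=\text{fibre of }\ R\Gamma(G_{F,\Sigma},T)\to\tau_{\geq2}R\Gamma(\R,T)\otimes R,\\
C&=\text{fibre of }\ D\to R\!\Hom(\sE,\Z_2)[-1],
\end{align*}
where the second map comes from local duality at $2$. These complexes are perfect and commute with base change. As $V$ has no invariants, Poitou--Tate duality shows that their residual cohomology lies in degrees $1$ and $2$. By the Euler characteristic formula, $D$ is represented by a matrix $M\colon R^{a+1}\to R^a$, with $a$ bounded in terms of $\#\Sigma$, and $C$ is square.

Suppose for a moment that every place of $\Sigma$, other than the silent primes, splits in $F$. Let $C_f$ be the Selmer complex with the Kummer condition at every place. It is square, and $H^1(C_f\otimes^L\F_2)=\Sel_2(E/F)$, the tensor product being over $\Z_2$. Local duality gives a fibre sequence
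\begin{equation}\label{tri}
C_f\to C\to(Y\otimes R)[-2],
\end{equation}
where $Y$ is dual to the $2$-part of $E(\Q_2)/E_0(\Q_2)\oplus\bigoplus_{q\in\Sigma,\ q\text{ odd}}E(\Q_q)_{\rm tors}$.

For $q$ unramified in $F$, let $P_q=1-a_q\varphi_q^{-1}/q+\varphi_q^{-2}/q$, omitting the last term if $q$ is bad. Put $\theta_m'=\theta_m\prod_{q\in S,\ q\text{ odd}}P_q$. The purpose of this section is to prove

\begin{theorem}\label{etnc}
For all $m$ and $F$, we have $\theta'_m\in\delta(C)R^\times$.
\end{theorem}

We first construct auxiliary fields. In this section, ``bounded'' and $O(1)$ allow dependence on $E$, $S$, $m$ and $F$, but not on $n$.

\begin{lemma}\label{tower}
For each $n\geq3$ there is a real cyclic field $F_n$ of degree $2^n$, ramified at a bounded number of primes $\ell\notin\Sigma$, with the following properties.
\begin{enumerate}[(a)]
\item Each $\ell$ is either silent, or splits in $F$ and has $v_2(\#E(\F_\ell))$ bounded.
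\item Let $\Sigma_n$ consist of $\Sigma$ and these primes. The complex $C$ attached to $F_n$ and $\Sigma_n$ has cohomology of bounded dimension modulo $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will arrange that $F_n$ has exactly two primes above $2$, and at most two above each odd prime of $\Sigma$. Let $\Gamma=\Z/2^n$. The algebra $F_n\otimes\Q_2$ and the module $\sE$ are then known in advance, up to an automorphism of $\Gamma$.

The module $\sE$ has one more generator than relations, so $\sE/2$ has a free $\F_2[\Gamma]$-summand of rank one. Its image $\mathscr F$ in $H^1(F_n\otimes\Q_2,V)$ is cyclic. It has bounded index in the annihilator of $\sE$, since both have dimension $2^n+O(1)$. As $\dim\mathscr F^\Gamma\leq1$, the preimage $\mathscr F_0$ of $\mathscr F$ in $H^1(\Q_2,V)$ has dimension at most $\dim H^0(\Q_2,V)+1$.

Let $\sS\subset H^1(\Q,V)$ be defined by $\mathscr F_0$ at $2$, the Kummer condition at $\infty$, and the unramified condition elsewhere. Let $\sS^*$ be its dual Selmer group. The Greenberg--Wiles formula gives $t:=\dim\sS\leq\dim\sS^*$. Choose $t$ linear forms on $H^1(G_{\Q,\Sigma},V)$ which are independent on both $\sS$ and $\sS^*$.

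By Lemma~\ref{cheb}, each form is $c\mapsto c(\sigma)\in V/(\sigma-1)V$ for some $\sigma\in G_{F(\mu_{2^\infty})}$ of order $2$ on $V$. This group maps onto $\SL_2(\Z_2)$, so after a small perturbation $\sigma$ has trace different from $2$ on $T$. There are finitely many forms, so we may fix these elements independently of $n$. Choose primes $\ell_1,\dots,\ell_t\equiv1\pmod{2^{n+1}}$ whose Frobenius elements approximate them closely. These primes satisfy (a).

Let $F_n$ be cut out by a character $\sum_{i=0}^t\xi_i$ with values in $\Gamma$, where $\xi_i$ has order $2^n$ and conductor $\ell_i$. Here $\ell_0$ is a silent prime which splits in $\Q(\mu_{2^{n+1}},\sqrt q:q\in\Sigma)$. The quartic residue symbols of the primes $q\in\Sigma$ modulo $\ell_0$ can be prescribed independently as signs, because the fourth root of a squarefree integer greater than $1$ lies in no abelian field. Choose them so that $\sum\xi_i(q)\not\equiv0\pmod4$ for each $q$. The value at $2$ is even, so the decomposition is as required.

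The group $H^1$ in (b) consists of the classes in $H^1(G_{F_n,\Sigma_n},V)$ which are Kummer at infinity and annihilate $\sE$. It has a subgroup of bounded index whose classes lie in $\mathscr F$ and vanish at the odd places above $\Sigma_n$. A $\Gamma$-invariant class in this subgroup descends to a class $c$ over $\Q$ satisfying the conditions of $\sS$ away from the $\ell_i$. Since $\sS^*$ surjects onto $\bigoplus H^1_{\rm ur}(\Q_{\ell_i},V)$, reciprocity makes $c$ unramified at each $\ell_i$. It dies in a totally ramified extension, so it is trivial there. Hence $c=0$. As $\Gamma$ is a $2$-group, the subgroup is zero. Finally $H^2$ has the same dimension as $H^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{etnc}]
We proceed in three steps.

\paragraph{Step 1: Kato's class.}
Kato attaches an Euler system for $T$ to a modular symbol and two auxiliary integers~\cite[Theorems 6.6 and 9.7, Example 13.3]{kat04}. Take a symbol whose denominator is a power $2^e>1$ and whose component for even characters is nonzero. One exists by Rohrlich's theorem~\cite[Theorem 13.5]{kat04}. Take both auxiliary integers to be $1$ modulo $m$ and $1+2^e$ modulo $2^{e+1}$. The resulting class $z^0\in H^1(G_{F,\Sigma},T)$ satisfies
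\[
\sum_{\sigma\in H}\bar\chi(\sigma)\exp^*(\sigma z^0)=r\,L^{(2m)}(E,\bar\chi,1)/\Omega(E),
\]
where $r\in\Q^\times$ has $2$-adic valuation depending only on $E$. Put $z=z^0\prod_{q\in S,\ q\text{ odd}}P_q$, viewed as a vector in $\ker M$.

The logarithm identifies $\widehat E(4\sO_F\otimes\Z_2)\subset\sE$ with the free $R$-module generated by four times the trace of $\zeta_m$. Pairing with this generator gives a map $D\to R[-1]$, that is, a row vector $\epsilon$. The dual of $\sE/\widehat E(4\sO_F\otimes\Z_2)$ has determinant $4P_2$: the formal group contributes $2$, and the special fibre contributes $2P_2$. Let $\Delta\in\ker M$ be the vector of signed maximal minors of $M$. Then, up to units,
\begin{equation}\label{eps}
\epsilon z=4rP_2\theta'_m,\qquad \epsilon\Delta=4P_2\delta(C).
\end{equation}

Apply this to $FF_n$ and $\Sigma_n$. The group ring is $R[[x]]/((1+x)^{2^n}-1)$, and the matrices have bounded size. Lift all the data to $R[[x]]$ and pass to a convergent subsequence. We write $M,z,\Delta,\theta',\delta$ for the limits. They satisfy $Mz=0$ and~\eqref{eps}. By Lemma~\ref{tower}(b), the image of $\delta$ in $\F_2[[x]]$ is nonzero.

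Apply a character $\chi$ of $H$, with values in the integers $\sO$ of a finite extension of $\Q_2$. Then $\Delta\neq0$, so $z$ is a multiple of $\Delta$ by an element of the fraction field of $\sO[[x]]$. Let $\pi$ be a uniformizer of $\sO$, and let $v_\pi$ denote the least valuation of the entries of a vector. We claim that
\begin{equation}\label{koly}
v_\pi(\Delta(x_0))\leq v_\pi(z(x_0))+O(1)
\end{equation}
for all $x_0\in\pi\sO$ at which both vectors are nonzero. The constant may depend on $\sO$, but not on $x_0$.

\paragraph{Step 2: Kolyvagin's argument.}
We follow~\cite[\S5.2]{rub00}, keeping the errors uniform. Take $k$ large, then $k'$ much larger, and then $n$ larger still. Specializing $T\otimes\Z_2[\Gal(FF_n/\Q)]$ at $(\chi,x_0)$ gives Galois modules $W_k$ and $W_{k'}$, free of rank two over $\sO/\pi^k$ and $\sO/\pi^{k'}$. Up to a bounded error from the real place, $v_\pi(\Delta(x_0))$ is the length of $H^2(G_{\Q,\Sigma_n},W_k)$.

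Let $Q$ be the set of odd primes of $\Sigma$ at which $\chi$ is unramified. For $q\in Q$, local duality bounds the length of $H^2(\Q_q,W_k)$ by $v_\pi(P_q(x_0))+O(1)$. At the other odd primes the length is bounded, either because $\chi$ is ramified or by Lemma~\ref{tower}(a). It is also bounded at $2$, because $E(\Q_2^{\rm ur})[2^\infty]$ is finite: the formal group has bounded torsion, and an infinite torsion group would force good ordinary reduction with split $2$-divisible group, hence complex multiplication by Serre--Tate theory.

Let $\sS\subset H^1(G_{\Q,\Sigma_n},W_k^*)$ be the group of classes trivial at all places of $\Sigma_n$, where $W_k^*$ is the Tate dual. Its number $t$ of generators is bounded. By the norm relations, $z(x_0)=\kappa_1\prod_{q\in Q}P_q(x_0)$ in $H^1(\Q,W_{k'})$, where $\kappa_1$ is the bottom class of an Euler system. Write $\ord$ for the length of the module generated by an element. By Poitou--Tate duality, it suffices to bound the length of $\sS$ by $k'-\ord\kappa_1+O(1)$.

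Use primes $q$ which split in $FF_n$ and whose Frobenius acts on $T$, to very high precision, as $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For products $b$ of such primes there are derivative classes $\kappa_b\in H^1(\Q,W_{k'})$, unramified outside $\Sigma_n$ and $b$. The singular part of $\kappa_{bq}$ at $q$ has the same order as the localization of $\kappa_b$ at $q$. This follows from~\cite[Theorems 4.5.1 and 4.5.4]{rub00}, applied to the twists of $T$ by the characters of $H'=\Gal(FF_n/\Q)$. The identities pass to the group ring, and so to $W_{k'}$, because an element of $\Z_2[H']$ whose character values are divisible by $2^K\#H'$ is divisible by $2^K$.

Given one class for $W_{k'}$ and one for $W_k^*$, we can choose $q$ so that localization lowers both orders by only $O(1)$. To see this, let $K$ be the field in which Frobenius has been prescribed. The fields $FF_n$ and $\Q(E[2^\infty])$ are linearly disjoint. The scalar $-1$ therefore shows that the kernel of restriction to $K$ is killed by $2$. The image of a restricted class is stable under $\SL_2(\Z_2)$, so it keeps its exponent modulo $\tau-1$. Allowing a further factor of $4$, the bad Frobenius elements for each class lie in a coset of index at least $4$ in $G_K$. Two such cosets cannot cover.

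Choose $q_1,\dots,q_t$ successively in this way. At step $i$, use $\kappa_{q_1\cdots q_{i-1}}$ and an element of largest order among those in $\sS$ which vanish at $q_1,\dots,q_{i-1}$. After multiplication by a bounded power of $\pi$, these elements of $\sS$, together with any element vanishing at all the $q_i$, generate a direct sum of cyclic modules. Since $\sS$ has $t$ generators, the kernel of its localization at all the $q_i$ has bounded length.

Put $e_i=k'-\ord\kappa_{q_1\cdots q_i}$, so that $0\leq e_i\leq e_{i-1}+O(1)$. The class $\pi^{k'-k-e_i}\kappa_{q_1\cdots q_i}$ lies in $H^1(\Q,W_k)$, because $V$ has no invariants. It is unramified at the later primes, and its singular part at $q_i$ has order at least $k-(e_{i-1}-e_i)-O(1)$. The singular parts of these $t$ classes thus span a submodule of colength at most $e_0+O(1)$. By reciprocity, the localization of $\sS$ annihilates that submodule. This proves~\eqref{koly}.

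\paragraph{Step 3: The power of $2$.}
We may enlarge $\sO$ in~\eqref{koly}, so $z/\Delta$ has no pole in the open unit disc. By~\eqref{eps}, neither does $\theta'/\delta$. This holds for every $\chi$, so $\delta$ divides $\theta'$ in $R[[x]][1/2]$. By Weierstrass preparation $R[[x]]/(\delta)$ is free over $R$, and so has no $2$-torsion. Hence $\delta$ divides $\theta'$ in $R[[x]]$.

Now set $x=0$. Up to units, the primes $\ell$ multiply both $\theta'_m$ and $\delta(C)$ by $\prod\#E(\F_\ell)$, which has bounded valuation. Cancelling this factor gives $\theta_m'=\lambda\delta(C)$ with $\lambda\in R$.

Finally evaluate at the trivial character. Over $\Q$ the complex $C_f$ is acyclic, so~\eqref{tri} shows that $\delta(C)$ has the valuation of $\Tam(E)\prod_{q\in\Sigma,\ q\text{ odd}}\#E_{\rm ns}(\F_q)$. So does $\theta'_m$, because $h(1)$ is a unit. Since $R$ is local, $\lambda$ is a unit.
\end{proof}

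\section{Congruences}

Call an abelian $2$-extension $F/\Q$ \emph{admissible} if it splits at $S$ and ramifies only at silent primes. Write $G=\Gal(F/\Q)$, and let $*$ be the involution $g\mapsto g^{-1}$ of its group ring. Say that $d\in\sD$ is \emph{adapted} to $F$ if its active prime factors split in $F$.

A $G$-invariant element of $\Sel_2(E/F)$ descends to $\Sel_2(E)$, so $\Sel_2(E/F)=0$. For an active prime $q$ which splits in $F$, let $\fq$ be the chosen prime of $F$ above it. Fix a basis of $V^{\varphi_q}$ depending only on the action of $\varphi_q$ on $V$. An \emph{index} at $q$ is a pair $i=(q,v_i)$ with $v_i$ in this basis. By global duality there is a unique $c_i\in H^1(F,V)$ which is Kummer away from $\fq$ and takes the value $v_i$ on a generator of inertia at $\fq$.

Let $d$ be adapted to $F$, and let $q\mid d$ be active. The Kummer image of $E_d$ at $q$ is a complement to the unramified subspace. Let $x_i$ be its element with value $v_i$ on inertia. Using the local Tate pairing, define a matrix over $\F_2[G]$ by
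\[
A(d)_{ii'}=\sum_{g\in G}\langle(g^{-1}c_i)_{\fq'},x_{i'}\rangle\,g,
\]
where $i$ and $i'=(q',v_{i'})$ run over the indices at the active primes of $d$, listed by increasing prime. Corestriction shows that $A(d)$ is compatible with passage to quotients of $G$. Its augmentation $A_0(d)$ has kernel $\Sel_2(E_d)$. The block belonging to two distinct primes does not depend on $d$.

\begin{lemma}\label{alt}
We have $A(d)_{i'i}=A(d)_{ii'}^*$. If $G$ has exponent $2$, then $A(d)$ is alternating.
\end{lemma}

\begin{proof}
The first claim is reciprocity for $g^{-1}c_i\cup c_{i'}$. For the second we use the period-index obstruction~\cite{one02}. It gives local quadratic forms $\mathcal Q$ which refine the Tate pairing, vanish on Kummer images, and sum to zero on global classes~\cite[\S4]{pr12}. These forms are unchanged by quadratic twisting~\cite[\S5]{kmr13}.

Reciprocity gives $\mathcal Q((c_i)_\fq)=0$. Also $\mathcal Q$ vanishes on $x_i$ and on the unramified class $(c_i)_\fq-x_i$. Hence the coefficient of $1$ in $A(d)_{ii}$ is zero. For $g\neq1$, apply reciprocity to the corestriction of $c_i$ to the fixed field of $g$. It gives $\mathcal Q((c_i)_\fq+(gc_i)_\fq)=0$. Both summands are isotropic, so the coefficient of $g$ is zero too.
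\end{proof}

Let $m$ be the least common multiple of $d$ and the conductor of $F$, and let $m_0$ be the product of its silent prime factors. Put $H=\Gal(F(\sqrt d)/\Q)$. Twisting by the quadratic character $\chi_d$ defines a ring homomorphism
\[
\Z_2[H]\to\Z_2[G],\qquad g\mapsto\chi_d(g)\,g|_F.
\]
Let $\Theta_d$ be the image of $\theta_m$, divided by $\Tam(E_d)$.

\begin{proposition}\label{modtwo}
The element $u=\theta_{m_0}/\Tam(E)$ is a unit of $\Z_2[G]$. The element $\Theta_d$ is integral, and
\[
\Theta_d\equiv u\det A(d)\pmod2.
\]
\end{proposition}

\begin{proof}
Fix a basis of the determinant of $C$ over $\Z_2[H]$ for which $\delta(C)=\theta'_m$, as Theorem~\ref{etnc} permits. Twisting carries $C$ to the corresponding complex for $E_d$ over $F$. Give $C_f$ a basis through~\eqref{tri}, using a presentation of $Y$ over $\Z_2$. The order of $Y$ is the $2$-part of $\Tam(E_d)\prod_{q\in S,\ q\text{ odd}}P_q$. Thus $\delta(C_f)=\Theta_d$ up to a constant in $\Z_2^\times$.

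Now reduce modulo $2$. The based complex $C$ no longer depends on the twist. At each active $q\mid m$, enlarge the local condition of $C_f$ to $\tau_{\leq1}R\Gamma(\Q_q,V)\otimes\F_2[G]$. The resulting complex does not depend on the twist either. Nor does the basis of its determinant, because the local terms are induced from $\F_2$, where a line has only one basis.

Since $\Sel_2(E/F)=0$, this complex is the free module $\Lambda$ on the $c_i$, placed in degree $1$. Let $\mathscr K_q$ be the Kummer image of $E_d$. The reduction of $C_f$ is
\[
\Lambda\to\bigoplus_q\bigl(H^1(\Q_q,V)/\mathscr K_q\bigr)\otimes\F_2[G].
\]
Hence $\Theta_d\equiv u_0\det A(d)$, with a unit $u_0$ independent of the twist.

Repeat this with the same $m$ and the trivial twist. Now $\mathscr K_q$ is the unramified subspace, and the matrix is the identity. Each active $q$ multiplies both $\theta_{m_0}$ and $\#Y$ by $\#E(\F_q)$, up to a constant unit. It follows that $u$ is integral and reduces to $u_0$.
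\end{proof}

Suppose now that $G$ has exponent $2$. For $\chi\in\widehat G$, write $\chi_d\chi=\chi_{d'}$, and define $\bh_d\in\Q[G]$ by $\chi(\bh_d)=h(d')$. Silent primes have Tamagawa number $1$. Thus~\eqref{theta} shows that $\Theta_d$ is $\bh_d$ times the twist of the unit
\begin{equation}\label{euler}
\prod_{p\mid m_0}\Bigl(1+(1+\iota_p)\,\frac{a_p-1-(p+1)\varphi_p}{2}\Bigr)\in\Z_2[H],
\end{equation}
where $\iota_p$ generates inertia. Twisting does not change this unit modulo $2$. Therefore $\bh_1$ is a unit and $\bh_d\equiv\bh_1\det A(d)\pmod2$. In particular, $h(d)$ is odd exactly when $A_0(d)$ is invertible.

We need a finer statement when $s=\dim\ker A_0(d)$ is positive. Choose, by a fixed rule depending only on $A_0(d)$, a set of $s$ indices onto which the kernel projects isomorphically. The complementary principal submatrix of $A(d)$ is invertible. Let $B(d)$ be its Schur complement. This is an alternating $s\times s$ matrix with entries in the augmentation ideal.

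\begin{proposition}\label{pfaff}
Suppose $G$ has exponent $2$, and let $K\geq1$. There are an alternating matrix $N$ over $\Z_2[G]$ and a unit $\lambda$ such that
\[
\bh_d\equiv\lambda\det N\pmod{2^K},\qquad N\equiv B(d),\quad\lambda\equiv\bh_1\pmod2.
\]
\end{proposition}

\begin{proof}
Put $W=E_d[2^{K+1}]$. A class in $\Sel_2(E_d)$ which dies over $F(\sqrt d,W)$ is inflated from $\Gal(\Q(E[2^{K+1}])/\Q)$. It is then unramified outside $S$, and so lies in $\Sel_2(E)=0$. By Lemma~\ref{cheb}, we can choose primes $w_1,\dots,w_s$ which split in $F(\sqrt d)$, have Frobenius $\tau$ on $W$, and make
\[
\Sel_2(E_d)\to\bigoplus_i H^1_{\rm ur}(\Q_{w_i},V)
\]
an isomorphism. Include these primes in $m$. Their Euler factors cancel against their contribution to $Y$, so $\delta(C_f)$ is still $\Theta_d$ up to a constant unit.

For each such prime $w$, the group $H^1(\Q_w,W)$ is the sum of two free isotropic lines in duality. One is the unramified line, and the other is the transverse line $\Hom(\Gal(\Q_w(\mu_w)/\Q_w),W^\tau)$. The point of order $2$ in $E(\Q_w)$ is divisible by $2$. Hence the transverse line reduces modulo $2$ to the Kummer image of a ramified quadratic twist. Using these lines, enlarge $A(d)$ to a matrix $A'$ with indices at the $w_i$ as well. The proof of Lemma~\ref{alt} shows that $A'$ is alternating. Taking the same Schur complement as before turns it into
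\[
\begin{pmatrix}B&Z\\Z^t&Z'\end{pmatrix},\qquad B=B(d),
\]
and $Z$ is invertible by the choice of the $w_i$. Thus $A'$ is invertible. Its determinant is the square of a unit of $\F_2[G]$, and so equals $1$.

Work over $\Z/2^{K+1}[G]$. Let $C_{\rm tr}$ be obtained from $C_f$ by replacing the unramified lines at the $w_i$ with the transverse lines. Base it using bases of the local terms over $\Z/2^{K+1}$. The proof of Proposition~\ref{modtwo} gives $\delta(C_{\rm tr})\equiv u\det A'=u\pmod2$, so $C_{\rm tr}$ is acyclic. The Selmer module of $W$ over $F$, relaxed at the $w_i$, is therefore the graph of a matrix $N$ from the unramified coordinates to the transverse ones. Up to a constant unit,
\[
\Theta_d\equiv\delta(C_{\rm tr})\det N\pmod{2^{K+1}}.
\]
The graph is isotropic by reciprocity, so $N^t=-N$. Thus $N$ is alternating modulo $2^K$, and we lift that reduction to an alternating matrix over $\Z_2[G]$.

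Modulo $2$, the matrix $N$ is the lower right block of $(A')^{-1}$. This block is
\[
Z^{-1}B(1+Z_1B)^{-1}(Z^t)^{-1},\qquad Z_1=(Z^t)^{-1}Z'Z^{-1}.
\]
We have $B(1+Z_1B)^{-1}=B+BZ_2B$, where $Z_2=Z_1+Z_1BZ_1+\cdots$ is alternating. Since the augmentation ideal is nilpotent, successive approximation gives a strictly upper triangular $U$ with $U+U^t+U^tBU=Z_2$. Then
\[
B+BZ_2B=(1+UB)^tB(1+UB).
\]
So a change of basis makes $N\equiv B\pmod2$. It multiplies $\det N$ by the square of a unit, which is $1$ modulo $2$. Dividing by the twist of~\eqref{euler} finishes the proof.
\end{proof}

\section{Cancellation}

Put $\sL=\log\log X$, and call a prime \emph{large} if it exceeds $\exp(\sL^5)$.

\begin{lemma}\label{bilinear}
Let $F$ be admissible, with bounded degree and conductor $\exp(O(\sL^4))$. Let $e$ have $O(\sL)$ prime factors, and let $Y\leq X$. Let $(a,b)$ run over the pairs of large active primes with $ab\leq Y$ for which $eab\in\sD$ is adapted to $F$.

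Suppose that $|f(a,b)|\leq1$, and that $f(a,b)$ depends only on $A(eab)$, the actions of $\varphi_a$ and $\varphi_b$ on $V$, the positions of $a$ and $b$ among the prime factors of $eab$, and their Legendre symbols at the primes ramified in $F$. Suppose that $f$, as a function of the matrix, changes sign when a fixed $\nu\in\F_2[G]$ is added to a fixed entry of the $(a,b)$ block and $\nu^*$ is added to the transposed entry. Then
\[
\sum f(a,b)\ll Y(\log X)^{O(1)}\exp(-\sL^3).
\]
\end{lemma}

\begin{proof}
Cut the ranges of $a$ and $b$ into intervals of relative length $\exp(-\sL^3)$. Discard the boxes which meet the boundary, have equal intervals, or have an interval containing a prime factor of $e$. The error is acceptable.

Sort $a$ according to its Frobenius on $V$, its square classes at $S$, its Legendre symbols at the primes dividing $e$ or ramified in $F$, its blocks with the active primes of $e$, and its diagonal block for each of the two ramified local twists. Sort $b$ likewise. There are $(\log X)^{O(1)}$ classes. On a pair of classes, $f$ is a function of the $(a,b)$ block and the symbol $(\frac ab)$, and it has mean zero in the block. It therefore suffices to bound the sum of a nontrivial character of the block, possibly multiplied by $(\frac ab)$. By Lemma~\ref{alt} and quadratic reciprocity, we may assume that the upper endpoints of the two intervals satisfy $Y_1\leq Y_2$.

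Let $K\subset F(V)$ be the fixed field of $\varphi_b$, and let $\mathfrak b$ be its chosen prime of degree one above $b$. The character of the block has the form $\xi_a(\mathfrak b)$, where
\[
\xi_a(\sigma)=\prod_{i'}e_2\bigl(c_{a,i'}(\sigma),v_{i'}\bigr)\qquad(\sigma\in G_K).
\]
Here $e_2$ is the Weil pairing, and the $v_{i'}$ form the basis of $V^{\varphi_b}$. The $c_{a,i'}$ are combinations of conjugates of the classes $c_i$ at $a$, and they are not all zero. Thus $\xi_a$ is a quadratic character of $G_K$.

Choose an inertia element above $a$ on which the values $y_{i'}$ of the $c_{a,i'}$ are not all zero. On its conjugates, $\xi_a$ takes the values $\prod e_2(gy_{i'},v_{i'})$ for $g\in\GL(V)$. These are not all $1$, since $\GL(V)$ spans the endomorphisms of $V$. They are not all $-1$, since their product over the subgroup of order $3$ is $1$. So $\xi_a$ is ramified above $a$, even after we absorb $(\frac ab)$ into it. It is unramified at all other large primes. In particular the $\xi_a$ are distinct. Their conductors and the discriminant of $K$ are at most $(D_0Y_1)^{O(1)}$, where $D_0=\exp(\sL^4)$.

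We finish with the usual bilinear estimate. H\"older's inequality with a fixed exponent $t$ replaces $\mathfrak b$ by ideals $\mathfrak n$ of norm at most $Z=Y_2^t$. Apply Cauchy--Schwarz in $\mathfrak n$, with a smooth weight. For $a\neq a'$, the convexity bound for Hecke $L$-functions bounds the smoothed sum of $\xi_a\xi_{a'}(\mathfrak n)$ by $O(Z^{1/2}(D_0Y_1)^c)$, where $c$ depends only on the degree. Hence
\[
\Bigl|\sum_{a,b}\xi_a(\mathfrak b)\Bigr|^t\ll D_0^{O(1)}Y_1^{t-1}Z^{1/2}\bigl(Y_1Z+Y_1^{2+c}Z^{1/2}\bigr)^{1/2}.
\]
For $t\geq2c+2$, the sum is $O(D_0^{O(1)}Y_1^{1-1/(2t)}Y_2)$. Since $Y_1>\exp(\sL^5)$, this remains acceptable after summing over all boxes and classes.
\end{proof}

Call $d\in\sD$ \emph{nondegenerate} if it has a large active prime factor, and if for each such factor $p$ the following holds: there is no vector $y\neq0$ such that both $y$ and $A_0(d)y$ vanish at all indices belonging to large primes other than $p$.

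\begin{lemma}\label{nondeg}
All but $o(X)$ of the $d\leq X$ in $\sD$ are nondegenerate.
\end{lemma}

\begin{proof}
By the Tur\'an--Kubilius inequality, we may assume that $d$ has at most $2\sL$ prime factors, that at most $6\log\sL$ of them are not large, and that at least $\sL/2$ are large and active. There are then $\sL^{O(1)}$ possibilities for the position of $p$ and the vector $y$.

Suppose first that $y$ vanishes at $p$. Fix the product $d_1$ of the prime factors of $d$ which are not large. The nonzero class $c=\sum y_ic_i\in H^1(\Q,V)$ is locally trivial at all large primes of $d$, except possibly $p$. It cuts out an $S_4$-field with logarithmic discriminant $O(\sL^6)$. The only quadratic subfield is that of $\Q(V)$, so Stark's theorem~\cite{sta74} keeps any exceptional zero uniformly away from $1$.

The class $c$ is locally nontrivial at a set of primes of density $3/8$. By the effective Chebotarev theorem~\cite{lo77}, the large ones below $\sqrt X$ have reciprocal sum $(3/8+o(1))\sL$. Split them into two sets, each with reciprocal sum at least $\sL/6$. Then $d$ has no prime factor in one of these sets. The upper bound sieve gives $O(Xd_1^{-1}(\log X)^{-1/6})$ such $d$. Since $\sum1/d_1\ll\sL^5$, the total is $o(X)$.

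Suppose next that $y_i\neq0$ for an index $i$ at $p$. Take one index at each of the first $t$ large active primes other than $p$, where $t$ is a sufficiently large multiple of $\log\sL$. The indicator that $A_0(d)y$ vanishes at these indices is
\[
2^{-t}\sum_I\prod_{i'\in I}(-1)^{(A_0(d)y)_{i'}},
\]
with $I$ running over their subsets. The empty set contributes $X\sL^{O(1)}2^{-t}=o(X)$ in total. Any other term changes sign when $1$ is added to the entries $(i,i')$ and $(i',i)$, for a fixed $i'\in I$. Apply Lemma~\ref{bilinear} with $F=\Q$ and sum over $e$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Lemma~\ref{reduce}, it remains to prove Proposition~\ref{sum}. We treat $v=0$ and $v>0$ separately, after some common preparation.

Let $J=k+v$. Call a prime \emph{variable} if it is silent and congruent to $1$ modulo $16$. For each variable prime $p$, fix a quartic character $\eta_p$ modulo $p$. Almost every $d\leq X$ has a variable prime factor in each of the ranges
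\[
\sL^{3+(i-1)/J}<\log p\leq\sL^{3+i/J},\qquad 1\leq i\leq J.
\]
Let $p_i$ be the least one in the $i$th range, and write $d=np_1\cdots p_J$. Cut the ranges into intervals of relative length $1/\log X$, and let $X_i$ be the upper endpoint of the interval containing $p_i$. At a total cost of $o(X)$, we replace the condition $d\leq X$ by $n\leq X/(X_1\cdots X_J)$. We may also assume that $d$ is nondegenerate and has at most $2\sL$ prime factors. It now suffices to fix the intervals and save an arbitrary power of $\log X$.

For fixed $n$, consider the variable primes in these intervals which do not divide $n$. Call two of them equivalent if they lie in the same interval, are congruent modulo the modulus of the given residue class, and have characters $\eta_p$ agreeing at the primes of $S$ and the active primes of $n$. A \emph{$j$-grid} is a product of equivalence classes, one from each of the first $j$ intervals. There are $(\log X)^{O(1)}$ grids for each $n$. We identify a point $x$ of a grid with the product of its coordinates. The residue class of $nx$, its membership in $\sD$, and the matrix $A_0(nx)$ are constant on a grid.

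For a function $f$ on a $j$-grid with $j\geq2$, put $P=X_1\cdots X_j$ and
\[
U(f)=P^{-2}\sum_{x,x'}\ \prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}f(x^\omega).
\]
Here $\mathcal C$ is complex conjugation, and $x^\omega$ takes its $i$th coordinate from $x$ or $x'$ according to $\omega_i$. Repeated Cauchy--Schwarz shows that $U(f)\geq0$, and that for any functions $|b_i|\leq1$,
\begin{equation}\label{cs}
\Bigl|\sum_xf(x)\prod_ib_i(x_i)\Bigr|\leq P\,U(f)^{1/2^j}.
\end{equation}
The $b_i$ account for the condition that $p_i$ be least. When $j<J$, we fix $p_{j+1},\dots,p_J$ and absorb them into $n$.

Call $(x,x')$ a \emph{cube} if $x_i\neq x_i'$ for all $i$. The other pairs contribute $O(\exp(-\sL^3))$ to $U(f)$. For a cube, the characters $\eta_{x_i}\eta_{x_i'}^{-1}$ cut out an admissible field to which $nx$ is adapted. Its group is $G=(\Z/4)^j$, with dual generators $g_1,\dots,g_j$. We form $A(nx)$ over $\F_2[G]$ and put $\nu=\prod(g_i-1)$. The characters of $\overline G=G/G^2$ correspond to the vertices $x^\omega$.

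Let $\tp(y)$ be the coefficient of $g_1\cdots g_j$ in the image of $y$ in the group ring of $\overline G$. Modulo $2$, the image of $\nu$ is the norm element, so $\tp(y\nu)$ is the augmentation of $y$. For a unit $\lambda\in\Z_2[\overline G]$, put $\Pi(\lambda)=\prod_\chi\chi(\lambda)^{\chi(g_1\cdots g_j)}$. Taking the ratio of the specializations $g_i=\pm1$, one variable at a time, gives
\begin{equation}\label{Pi}
\Pi(1+2y)\equiv1+2^{j+1}\tp(y)\pmod{2^{j+2}}.
\end{equation}

In each case we will show that the product over a cube is a function of $A(nx)$ with the sign change required by Lemma~\ref{bilinear}.

\paragraph{Case i: $v=0$.}
Only grids with $A_0(nx)$ invertible contribute. Take $j=k-1\geq2$ and $f(x)=\psi(h(nx))$. Fix a cube, and let $\Theta=\Theta_{nx}\in\Z_2[G]^\times$.

Our characters are trivial at $S$, and $E$ has root number $1$. By the functional equation, $\tau(\chi)L(E,\bar\chi,1)$ is unchanged when $\chi$ is inverted. The Euler factors in~\eqref{theta} occur only at the primes $p$ of the cube. Each is a unit, and inversion changes it by a multiple of $p-1$. The idempotent selecting the characters unramified at $p$ has denominator dividing $4$, while $16\mid p-1$. Hence
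\[
\Theta^*\equiv\Theta\pmod4.
\]

Inversion acts freely on each nontrivial coset of $G^2$. The image of $\Theta$ in $\Z_2[\overline G]$ therefore has the form $c+2y$, with $c$ an odd constant. Moreover $\tp(y)\equiv t(\Theta)\pmod2$, where $t$ sums the coefficients over one element of each inverse pair in $g_1\cdots g_jG^2$. The point is that $t(\Theta)$ modulo $2$ depends only on $\Theta$ modulo $2$. By~\eqref{Pi} and Proposition~\ref{modtwo}, the product of $f$ over the cube is
\[
(-1)^{t(u\det A(nx))}
\]
times a factor coming from~\eqref{euler}. That factor depends only on the cube and the Legendre symbols of $n$ at its primes. The unit $u$ depends only on the cube and the silent part of $n$. It is $*$-invariant modulo $2$, because $\Theta$ and $\det A(nx)$ are.

Apply nondegeneracy to a column of $A_0(nx)^{-1}$ belonging to a large prime. We obtain indices $i,i'$ at distinct large primes with $(A_0(nx)^{-1})_{ii'}=1$. Adding $\nu$ and $\nu^*$ to the corresponding entries changes $u\det A(nx)$ by
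\[
\rho\nu+(\rho\nu)^*+\gamma\nu\nu^*,
\]
where $\rho$ has augmentation $1$ and $\gamma^*=\gamma$. On the first two terms together, $t$ takes the value $\tp(\rho\nu)=1$. The last term has a $*$-invariant integral lift divisible by $\prod(g_i+g_i^{-1})$. Its image in $\Z_2[\overline G]$ is divisible by $4$, so $t$ vanishes on it. Thus the product over the cube changes sign.

\paragraph{Case ii: $v>0$.}
Fix $n$, a $J$-grid, and a point $x_0$ of the grid. The characters $\chi_{xx_0}$, as $x$ runs over the grid, cut out an admissible field whose group has exponent $2$. Apply Proposition~\ref{pfaff} to $nx_0$ with $K=v+k+1$, and write $\lambda(x)$ and $N(x)$ for the values at $\chi_{xx_0}$. The entries of $N(x)$ are even, so only grids with $0<s\leq v$ contribute. We have
\[
\phi(nx)=\psi(\lambda(x))\,\Phi(N(x)),
\]
where $\Phi$ is the following function on alternating $s\times s$ matrices over $\Z/2^K$. It equals $\psi(2^{-v}\det N)$ if $N\equiv0\pmod2$ and $v_2(\det N)=v$, and it is zero otherwise.

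Multiply the first row and column of an even matrix $N$ by $1+2^{k-1}$. This leaves $N$ unchanged modulo $2^k$, but multiplies $\Phi$ by $\psi(1+2^k)=-1$. So the Fourier expansion of $\Phi$ involves only additive characters $\Xi$ of order $2^{j+1}$ with $k\leq j\leq J$. There are boundedly many, and it suffices to apply~\eqref{cs}, in the first $j$ variables, to
\[
f(x)=\psi(\lambda(x))\,\Xi(N(x)).
\]

Write $\Xi^{2^j}=(-1)^\beta$, where $\beta$ is a nonzero linear form on alternating matrices over $\F_2$. On a cube, the values of $\lambda$ and $N$ are those of their twisted images in $\Z_2[\overline G]$. These images reduce to $\bh_1$ and $B(nx)$ modulo $2$. Since $j\geq k$, formula~\eqref{Pi} shows that $\lambda$ contributes $\psi(\Pi(\bh_1))$, which depends only on the cube. The alternating sum of the values of $N$ is $2^j\tp(N)$. The product of $f$ over the cube is therefore
\[
\psi(\Pi(\bh_1))\,(-1)^{\beta(\tp B(nx))}.
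\]
It does not depend on the choices of $\lambda$ and $N$, and it depends on $\Xi$ only through $j$ and $\beta$.

Let $l_i$ be the $i$th coordinate function on $\ker A_0(nx)$. Adding $\nu$ and $\nu^*$ to the entries $(i,i')$ and $(i',i)$ changes $\tp B(nx)$ by $l_i\wedge l_{i'}$, since the norm element kills the augmentation ideal. By nondegeneracy, the $l_i$ at large primes span the dual of the kernel, even if any one prime is omitted. Choose $i$ at a large prime with $\beta(l_i\wedge\cdot)\neq0$, and then $i'$ at a different large prime with $\beta(l_i\wedge l_{i'})=1$. Again the product over the cube changes sign.

\paragraph{Conclusion.}
Fix $j$, and in Case ii also fix $s$ and $\Xi$. Since $U\geq0$, we may extend its sum to all $n\leq X/P$ with at most $2\sL$ prime factors, and all $j$-grids on which $nx\in\sD$ is nondegenerate with the required value of $s$. In Case ii, $f$ is defined on the added grids by applying Proposition~\ref{pfaff} to them.

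Interchange the sums over $n$ and over cubes. For a fixed cube, the conditions on $n$ say that it is prime to the cube, that it has at most $2\sL$ prime factors, that $nx\in\sD$ is adapted to the field of the cube, and that $A_0(nx)$ is of the required kind. Choose $i,i'$ as above by a fixed rule depending on $A_0(nx)$ and on which indices are large. Split the sum according to the $O(\sL^2)$ possible choices.

Let $a,b$ be the primes to which $i,i'$ belong, and write $nx=eab$. Adding $\nu$ does not alter $A_0(nx)$, so it preserves all these conditions and choices. Lemma~\ref{bilinear} therefore applies for each $e$. Summing over $e$ and over the cubes gives
\[
\sum_{n,\ \text{grids}}U(f)\ll\frac XP(\log X)^{O(1)}\exp(-\sL^3).
\]
There are at most $(X/P)(\log X)^{O(1)}$ terms. By~\eqref{cs} and H\"older's inequality, the chosen intervals contribute
\[
O\bigl(X(\log X)^{O(1)}\exp(-2^{-J}\sL^3)\bigr)
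\]
to the sum of $\phi$. This saves every power of $\log X$. Proposition~\ref{sum} follows, and with it Theorem~\ref{main}.

\end{document}
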